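\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}

\title[Weak cosmic censorship]{Weak cosmic censorship for hedgehog solutions of the Einstein--Skyrme model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove weak cosmic censorship for the spherically symmetric Einstein--Skyrme system, in every degree and for every value of the gravitational coupling. The solution is global in Bondi time for a set of data of arbitrary size which is open and dense in a scale-invariant topology of bounded variation. We prove the same theorem for the spherically symmetric, purely magnetic $SU(2)$ Einstein--Yang--Mills system.
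\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the $(3+1)$-dimensional Skyrme model coupled to gravity. The unknowns are a Lorentzian metric $g$ of signature $(-+++)$ and an $SU(2)$-valued field $U$. With $A=U^\dagger dU$ and in suitable units, the Lagrangian is
\[
\frac{1}{4\alpha}\operatorname{Scal}(g)+\frac14\operatorname{Tr}(A_\mu A^\mu)+\frac1{32}\operatorname{Tr}\bigl([A_\mu,A_\nu][A^\mu,A^\nu]\bigr),
\]
where $\alpha>0$ is $4\pi$ times Newton's constant. We take a spherically symmetric metric in Bondi form,
\[
g=-e^{2\beta}N\,du^2-2e^{\beta}\,du\,dr+r^2d\omega^2,\qquad N=1-\mu,\quad \mu=\frac{2m}r,
\]
and a hedgehog field $U=\cos f+i\sin f\,(x_j\sigma_j)/r$. Here $m$ is the Hawking mass. The matter Lagrangian becomes $-r^{-2}(\frac12K|\nabla f|^2+V)$ with
\begin{equation}\label{SK}
K=r^2+2\sin^2f,\qquad V=\sin^2f+\frac{\sin^4f}{2r^2}.
\end{equation}
A purely magnetic $SU(2)$ Yang--Mills field, with the usual potential written as $1-f$, has a Lagrangian of the same form with
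\begin{equation}\label{YM}
K=1,\qquad V=\frac{f^2(2-f)^2}{4r^2}.
\end{equation}
We treat \eqref{SK} and \eqref{YM} together.

The level sets of $u$ are outgoing light cones. To describe the incoming light rays, put
\[
G=e^\beta N,\quad \nu=-\frac G2,\quad D=\pa_u+\nu\pa_r,\quad a=\sqrt K\,\pa_rf,\quad b=\sqrt K\,\frac{Df}{\nu}.
\]
The field equations are
\begin{gather}
\pa_r\beta=\frac{\alpha a^2}{r},\qquad \pa_rm=\alpha\Bigl(\frac{Na^2}2+V\Bigr),\label{E1}\\
Dm=\alpha\nu\Bigl(\frac{Nb^2}2+V\Bigr),\label{E2}\\
K\square f+K_r\,\nabla r\cdot\nabla f+\tfrac12K_f|\nabla f|^2=V_f.\label{E3}
\end{gather}
Here $\nabla$ and $\square$ refer to the two-dimensional $(u,r)$ metric, and subscripts denote partial derivatives of $K(r,f)$ and $V(r,f)$. The angular Einstein equation follows from the Bianchi identity. On the axis $r=0$ we require $\beta=m=f=0$, so that $u$ is the proper time of the central observer. In the Skyrme case we have subtracted a multiple of $\pi$ from $f$, and the degree $f(\infty)/\pi$ is arbitrary.

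On Minkowski space, D.~Li \cite{Li} proved that smooth hedgehog data of any size have global solutions. With gravity, large data can collapse, and numerical work \cite{CCB,BCT} indicates that both models have naked singularities at the threshold of collapse. The statement which replaces global wellposedness is Penrose's weak cosmic censorship conjecture \cite{Pen}: for generic data, distant observers live forever without seeing a singularity. We prove this for \eqref{SK} and \eqref{YM}. In fact, \emph{every datum for which it fails lies on the boundary of an open set of data which form black holes}. Precise statements are in Section~\ref{S2}.

The known proofs for scalar fields do not apply directly. The angular part of the energy produces a potential of critical size $r^{-2}$ in the matter equation. It also destroys the sign of $\pa_rG$, which governs the blue-shift.

\medskip
\noindent\textbf{Main steps of the proof}

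\medskip
\noindent Step 1. Removal of the derivative nonlinearity.

We use the variable $w=\int_0^f\sqrt{K(r,y)}\,dy$. On small scales both models then reduce to the Einstein equations coupled to $\square w=2w/r^2$. The condition $2m<r$ alone forces $|w|\lesssim r$ near the axis. The quantity $Y=(\pa_r^2+\frac2r\pa_r)w$ is transported along incoming rays, with a source that loses no derivative.

\medskip
\noindent Step 2. An estimate in thin strips.

Label the incoming rays by their initial radius $v$, and let $\la=\pa_vr$. Then $1/\la$ measures the blue-shift. We show that the oscillation of $\pa_vw$ across a thin bundle of rays is almost conserved, with constants independent of the blue-shift. Where $\la$ is small, a weak pulse therefore carries enough mass to stop the outgoing cones from expanding.

\medskip
\noindent Step 3. Bounded blue-shift prevents singularities.

This is the main step. If $\la$ is bounded below, a singularity can only form by concentration on a scale much smaller than the remaining time. We select a concentration which no larger one precedes too closely, and show that it has finite mass after rescaling. Since its mass is almost monotone, there are long periods in which it hardly radiates. A limit along these periods is a nonradiating solution of positive mass. We prove that such a solution is static, and then that it is trivial, which is a contradiction.

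\medskip
\noindent Step 4. Stability and genericity.

By Step 3, a naked singularity has unbounded blue-shift. By Step 2, arbitrarily small perturbations of its data form black holes. A stability estimate in the scale-invariant norm shows that each of these perturbed data has a neighbourhood with the same behaviour.

\medskip
\noindent\textbf{Connection with other works}.
\begin{enumerate}
\item The variable $w$ is, up to a factor $r^2$ and cut-offs, the one introduced in \cite{Li}. The flat theorem was extended to lower regularity by Geba and Grillakis \cite{GG}. Jeong \cite{Je} recently proved global wellposedness in the energy space and soliton resolution. That the Skyrme and Yang--Mills fields agree on small scales was observed by Bizo\'n, Chmaj and Tabor \cite{BCT}, and is also used in \cite{Je}.

\item Weak cosmic censorship was proved for the spherically symmetric scalar field by Christodoulou \cite{C91,C93,C99}, with perturbations small in bounded variation. An and Tan \cite{AT} treated the charged scalar field, and Cicortas \cite{Ci} a model in $2+1$ dimensions.

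\item For the Einstein--Yang--Mills system, J.~Li and Wang \cite{LW1,LW2} proved extension principles. Athanasiou, Mondal and Yau \cite{AMY} proved a trapped surface criterion as the first part of a program towards censorship. For earlier work on classical Einstein--Skyrme solutions see \cite{FAG}. As far as we know, censorship was open for both systems.

\item Several ideas below have precedents. The reduction to a transport equation in Bondi coordinates goes back to \cite{C86}. The blue-shift instability is due to Christodoulou \cite{C99}, and a direct version is due to Liu and J.~Li \cite{LL}. For scalar fields, An and Tan \cite{AT} proved a continuation criterion in terms of the blue-shift. J.~Li \cite{JL} perturbed along rays which precede the singularity, and pointed out that this gives genericity in the sense of category when combined with Cauchy stability. We follow that scheme. The last part of Step 4 is a version of a theorem of Dafermos \cite{Da}. The rigidity argument in Step 3 is in the spirit of the channels of energy method \cite{DKM,KLS}. None of these results is used as a black box.

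\item As in \cite{C99,AT}, genericity refers to a scale-invariant topology, and we claim nothing about finer ones. For the scalar field, some naked singularities are stable in a finer topology \cite{SZ,Zh}.
\end{enumerate}

\section{Reformulation and main results}\label{S2}
Fix $\alpha>0$ and one of the models \eqref{SK}, \eqref{YM}. All constants may depend on $\alpha$. Define
\[
w=\int_0^f\sqrt{K(r,y)}\,dy,\qquad z=\frac wr,\qquad p=\pa_rw,\qquad Y=\pa_rp+\frac{2p}r .
\]
For $r>0$ the map $f\mapsto w$ is a diffeomorphism of $\mathbb R$. Data are given on the cone $u=0$, where $w$ determines $\beta$ and $m$ through \eqref{E1}.

\begin{defn}
Let $\mathcal D$ be the set of $w_0\in C^2([0,\infty))$ with $w_0(0)=\pa_rw_0(0)=0$ for which $N>0$ on the initial cone and the total mass $M=m(0,\infty)$ is finite. We write $p_0,Y_0$ for the initial values of $p,Y$. The topology on $\mathcal D$ is given by the (possibly infinite) distance
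\[
d(w_0,\bar w_0)=\int_0^\infty|Y_0-\bar Y_0|\,dr .
\]
\end{defn}
This distance is invariant under $w_0(r)\mapsto cw_0(r/c)$ and controls the total variation of $p_0-\bar p_0$. It is the analogue of the norm used in \cite{C93,C99}.

Let $v$ be the function with $Dv=0$ and $v=r$ on the initial cone. In the coordinates $(u,v)$, $D$ is the $u$-derivative. We put
\[
\la=\pa_vr,\qquad \kappa=\frac\la N,\qquad\text{so that}\quad \pa_v=\la\pa_r,\quad \la(0,v)=1 .
\]
The symbol $\pa_u$ always means the derivative at fixed $r$.

\begin{prop}[Local wellposedness]\label{P:loc}
Let $w_0\in\mathcal D$ and $v_2>0$. There are a maximal time $u_*(v_2)\in(0,\infty]$ and a unique solution of \eqref{E1}--\eqref{E3} on $\{0\le u<u_*(v_2),\ v\le v_2\}$ for which $\la>0$, $N>0$, and $\la,Y$ are continuous up to the axis. It depends only on $w_0|_{[0,v_2]}$. If $u_*(v_2)<\infty$, then $\inf\la=0$ or $Y$ is unbounded on this set.
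\end{prop}

If the ray $v_2$ reaches the axis at a regular point, we set $u_*(v_2)=\infty$. The proof, with the precise solution class, is in Appendix~\ref{AB}. Our first theorem removes $Y$ from the continuation criterion.

\begin{thm}[Bounded blue-shift prevents singularities]\label{T:blue}
If $u_*(v_2)<\infty$, then $\inf\la=0$ on $\{u<u_*(v_2),\ v\le v_2\}$.
\end{thm}

\begin{prop}[Stability]\label{P:stab}
Let $w_0\in\mathcal D$ and $u_1<u_*(v_2)$. If $\bar w_0\in\mathcal D$ and $\eps=\int_0^{v_2}|\bar Y_0-Y_0|\,dr$ is small enough, then $\bar u_*(v_2)>u_1$ and
\[
|\bar r-r|+|\bar\la-\la|+|\bar p-p|\lesssim\sqrt\eps\qquad\text{for }u\le u_1,\ v\le v_2 .
\]
The constants depend on $w_0,u_1,v_2$. Functions are compared at equal $(u,v)$, after extension across the axis as in Appendix~\ref{AB}.
\end{prop}

Let $u_*$ be the supremum of the $u_1$ such that the solution exists on $0\le u\le u_1$ for all $v$, and $r(u_1,v)\to\infty$ as $v\to\infty$. The region $u<u_*$ is the part of the spacetime seen from infinity. The time measured by a distant observer is the \emph{Bondi time}
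\[
T(u)=\int_0^ue^{\beta(u',\infty)}\,du',\qquad T_*=\lim_{u\uparrow u_*}T(u).
\]
In Section~\ref{S7} we check that $u_*>0$, that $T(u)$ is finite for $u<u_*$, and that $T_*=\infty$ implies completeness of future null infinity in the sense of \cite{C99b}.

We call $w_0$ \emph{exceptional} if $T_*<\infty$. We say that $w_0$ \emph{forms a black hole} if $T_*=\infty$, $u_*<\infty$, the Bondi mass $m(u,\infty)$ has a positive limit as $u\uparrow u_*$, and the axis is regular up to and beyond the time $u_*$. The main result is

\begin{thm}[Weak cosmic censorship]\label{T:main}
Let $\mathcal O$ be the interior of the set of data in $\mathcal D$ which form a black hole. For every exceptional $w_0$ there are $\chi_j\in C_c^\infty((0,\infty))$ such that
\[
w_0+\chi_j\in\mathcal O,\qquad d(w_0+\chi_j,w_0)\to0 .
\]
Hence all exceptional data lie in $\pa\mathcal O$, and $T_*=\infty$ on the open and dense set $\mathcal D\setminus\pa\mathcal O$.
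\end{thm}

\begin{rem}
The $\chi_j$ are smooth and compactly supported, so the theorem also holds within the smooth data of any fixed degree. Proposition~\ref{P:stab} shows that the topology is strong enough for the statement to have content: a small perturbation cannot create a black hole inside a given compact regular region.
\end{rem}

\section{Preliminary transformations and bounds}\label{S3}
Write $\Gamma=\mu-2\alpha V$ and $\Sigma=V_f/\sqrt K$. By \eqref{E1}, $\pa_rG=e^\beta\Gamma/r$. Since $\kappa\nu=-\frac12\la e^\beta$, it follows that
\begin{gather}
\pa_v\nu=D\la=\frac{\kappa\nu\Gamma}r,\qquad D(r\la)=\kappa\nu(1-2\alpha V),\label{I1}\\
\pa_v(rN)=\la(1-2\alpha V)-\frac{\alpha(\la a)^2}{\kappa}.\label{I2}
\end{gather}
Equation \eqref{E2} gives
\begin{equation}\label{I3}
D\kappa=\frac{\alpha\kappa\nu b^2}r\le0,\qquad\text{hence}\quad \la\le\kappa\le\frac1{N(0,v)} .
\end{equation}
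Also $m$ increases with $v$ and decreases with $u$, so $m\le M$. The two-dimensional metric is $-2\la e^\beta du\,dv$, so $D\pa_v=\kappa\nu\square$. Thus \eqref{E3} takes the forms
\begin{equation}\label{I4}
D(\la a)=\nu\Bigl(\kappa\Sigma-\frac{K_r}{2K}\la b\Bigr),\qquad
\pa_v(\nu b)=\nu\Bigl(\kappa\Sigma-\frac{K_r}{2K}\la a\Bigr).
\end{equation}

We now derive the equation for $w$. Define $P,Q,R$ by
\[
P=\int_0^f\pa_r\sqrt{K(r,y)}\,dy,\qquad \frac{P-Q}r=\int_0^f\pa_r^2\sqrt{K(r,y)}\,dy,
\]
and $\Sigma+(P-Q)/r=2w/r^2+R$. For \eqref{YM} we have $P=Q=0$ and $R=rz^3-3z^2$. For \eqref{SK}, with $B=1+2r^{-2}\sin^2y$,
\begin{equation}\label{PQR}
\begin{gathered}
P=\int_0^fB^{-\frac12}dy,\qquad Q=\int_0^fB^{-\frac32}dy,\\
R=-\frac r2\int_0^f\bigl(3B^{\frac32}-3B^{\frac12}+B^{-\frac12}-B^{-\frac32}\bigr)dy .
\end{gathered}
\end{equation}
The last formula is the flat computation of \cite[Section 3]{Li}. It is checked by differentiating in $f$ and using $\cos2f=1+r^2-K$.

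We have $p=a+P$ and $Dw=\nu(b+P)$. Using $|\nabla r|^2=N$ and $\square r=\Gamma/r$, the chain rule and \eqref{E3} give $\square w=\Sigma+N(P-Q)/r+P\Gamma/r$. That is,
\begin{equation}\label{W}
\square w=S:=\frac{2z+\mathcal R}r,\qquad \mathcal R=rR+\mu Q-2\alpha VP .
\end{equation}
Equivalent forms are
\begin{equation}\label{W2}
D\pa_vw=\kappa\nu S,\qquad 2\pa_up=\pa_r(Gp)-e^\beta S .
\end{equation}
Applying $\pa_r+2/r$ to the second one, we find that $Z=\la^2Y$ satisfies
\begin{equation}\label{Z}
DZ=\tfrac12\la^2e^\beta F,
\end{equation}
where
\begin{equation}\label{F}
r^2F=(\alpha a^2\Gamma+r\pa_r\Gamma-3\Gamma-2\mu)\,p-\alpha a^2(2z+\mathcal R)-\mathcal R-r\pa_r\mathcal R .
\end{equation}

The next lemma is proved in Appendix~\ref{AA}. In it, $\pa_r$ is the total derivative along a cone.

\begin{lem}\label{L:str}
One always has $|Q|\le|P|\le|z|$ and $0\le K_r/(2K)\le1/r$. The quantities $P/r$, $Q/r$, $V/r^2$, $R/r^2$ are smooth functions of $(r,w/r^2)\in[0,\infty)\times\mathbb R$. If $r\le L$ and $|z|\le L$, then, with constants depending on $L$,
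\begin{gather*}
|P|+|V-z^2|\lesssim r^{\frac12},\qquad V+|R|\lesssim z^2,\qquad r|\Sigma|\lesssim|z|,\\
r|\pa_rP|+r|\pa_rQ|\lesssim|P|+|a|,\qquad r|\pa_rV|+r|\pa_rR|\lesssim|z|(|z|+|a|).
\end{gather*}
\end{lem}

We measure the size of the field by the dimensionless quantities
\[
\sigma=\Bigl(\frac1r\int_0^rp^2\,ds\Bigr)^{\frac12},\qquad q=|p|+\sigma .
\]
Clearly $|z|\le\sigma$ and $|a|\le q$.

Consider a region $\{u\le u_1,\ v\le v_2\}$ on which $r$, $z$ and $\kappa$ are bounded. By \eqref{E1} and Hardy's inequality, $\mu\lesssim\sigma^2$. Lemma~\ref{L:str} and the identity $r\pa_r\mu=\alpha Na^2-\Gamma$ then give
\begin{gather*}
|\Gamma|\lesssim\min(1,\sigma^2),\qquad|\mathcal R|\lesssim\min(1,\sigma^2)(|P|+r),\\
r|\pa_r\Gamma|\lesssim q^2,\qquad r|\pa_r\mathcal R|\lesssim q^2(|p|+|P|+r).
\end{gather*}
Hence $r^2|F|\lesssim q^2(|p|+|P|+r)$. Along an incoming ray $\frac12e^\beta du=|dr|/N$, so
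\begin{equation}\label{Zest}
|Z(u,v)-Y_0(v)|\lesssim\int_{r(u,v)}^vq^2\,(|p|+|P|+s)\,\frac{ds}{s^2}.
\end{equation}
The integral is taken along the ray $v$, parametrized by its radius $s$. Note that $|p|+|P|\le q$.

Near the axis, the bound on $z$ is automatic.

\begin{lem}\label{L:z}
Let $r_*=\sqrt{\alpha/8}$. For every solution, $|z|\lesssim1$ and $z^2\lesssim V$ on $r\le r_*$. If $N\ge1/L$ on a cone segment $r_*\le r\le r_1$ with $r_1\le L$, then $|z|\lesssim_L1$ there.
\end{lem}

\begin{proof}
Let $\Psi=\sqrt2(1-\cos f)$ for \eqref{SK} and $\Psi=|f|$ for \eqref{YM}. As long as $\Psi\le1$ along the cone, we have $|\pa_r\Psi|\le|a|$ and $V\ge\Psi^2/(4r^2)$. On an interval where moreover $\alpha\Psi^2\ge4r^2$,
\[
-\pa_r(rN)=\alpha Na^2+2\alpha V-1\ge\alpha N(\pa_r\Psi)^2+\frac{\alpha\Psi^2}{4r^2}\ge\frac{\alpha\sqrt N\,\Psi|\pa_r\Psi|}{r}.
\]
Thus $\sqrt{rN}+\frac\alpha4\Psi^2r^{-3/2}$ is nonincreasing on the interval. Since $\Psi=O(r^2)$ at the axis, a maximal such interval starts at a radius $s>0$ with $\alpha\Psi^2=4s^2$. There the monotone quantity is at most $2\sqrt s$. Hence $\alpha\Psi^2\le8r^2$, and by continuity this holds for all $r\le r_*$.

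For \eqref{YM} we have $|w|=\Psi$. For \eqref{SK} we have $|f|\le\pi/2$ and $|w|\le\Psi+r|f|$. The first assertion follows. The second follows from $|\pa_rw|\le|a|+|w|/r$ and $\alpha\int_{r_*}^{r_1}a^2\,dr\le2Lm\le L^2$.
\end{proof}

In particular $p^2\lesssim a^2+V$ for $r\le r_*$, and so
\begin{equation}\label{sigmu}
\sigma^2\lesssim\mu\quad\text{for }r\le r_*,\quad\text{provided that }N\gtrsim1\text{ on the cone.}
\end{equation}

\section{Estimates in a thin strip}\label{S4}
The constants in the next lemma do not depend on a lower bound for $\la$, or for $N$ at positive times.

\begin{lem}\label{L:strip}
For every $L\ge1$ there are $\eta_0,C>0$ with the following property. Let $J=[v_1,v_1+\delta]\subset(0,L]$, $u_1<u_*(v_1+\delta)$ and $r(u_1,v_1)>0$. Assume that
\[
N\ge\frac1L,\ |p|\le L\ \text{ on }\{u=0,\ v\le v_1+\delta\},\qquad|z|\le L\ \text{ on }\{u\le u_1,\ v=v_1\}.
\]
If $\eta:=\delta/r(u_1,v_1)\le\eta_0$, then $\theta=\pa_vw$ satisfies
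\begin{equation}\label{strip}
\osc_J\bigl(\theta(u_1,\cdot)-p_0\bigr)\le C\eta^{\frac12},\qquad
\frac1\delta\int_J\theta(u_1,v)^2\,dv\le C\,\frac{\la(u_1,v_1)}\eta .
\end{equation}
\end{lem}

\begin{proof}
For $u\le u_1$, let $\rho,k,N_1,\nu_1,b_1$ be the values of $r,\kappa,N,\nu,b$ at $(u,v_1)$. Put
\[
\bar k(u)=\sup_J\kappa(u,\cdot)\le L,\qquad\gamma(u)=(\delta/\rho)^{\frac12}\le\eta^{\frac12}.
\]
The function $\gamma$ is increasing. Below, $\osc$ is the oscillation over $J$ at fixed $u$.

Since $\la\le\bar k$, we have $r\sim\rho$ and $\osc\log r\lesssim\gamma^2\bar k$. By \eqref{I2}, $\pa_v(rN)\le(\kappa/r)\,rN$, so $N\lesssim N_1$ on $J$. Integrating \eqref{I2} and using $N>0$ at the right endpoint, we get
\begin{equation}\label{s1}
\int_J\frac{(\la a)^2}\kappa\,dv\lesssim\rho N_1,\qquad\text{hence}\quad\int_J|\la a|\,dv\lesssim\gamma\rho\,\bar k^{\frac12}.
\end{equation}
Now $|\pa_vw|\le|\la a|+\la|w|/r$ gives $|z|\lesssim1$ on the strip. By Lemma~\ref{L:str} and \eqref{I1},
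\begin{equation}\label{s2}
\osc z+\osc P+\osc Q+\osc V+\osc R\lesssim\gamma,\qquad\osc\log|\nu|\lesssim\gamma^2\bar k .
\end{equation}

Next we show that
\begin{equation}\label{s3}
\osc\log\kappa\lesssim\gamma .
\end{equation}
At $u=0$ this follows from $|\pa_r\log N|\lesssim1/r$. By continuity, and since $\eta_0$ is small, we may assume that $\bar k\le2k$ up to the time considered. By \eqref{I1} and \eqref{I4},
\[
|\pa_vb|\lesssim\frac{|\la a|+\kappa+\kappa|b|}r,\qquad\text{so}\quad|b-b_1|\lesssim\gamma k^{\frac12}+\gamma^2k(1+|b_1|).
\]
Together with \eqref{s2} this yields
\[
\osc\frac{b^2\nu}r\lesssim\gamma\,(1+kb_1^2)\,\frac{|\nu_1|}\rho=\gamma\,\frac{|D\rho|}\rho+\frac\gamma\alpha|Dk|,
\]
where the equality is \eqref{I3}. The integral of the right side over $[0,u]$ is $O(\gamma(u))$, because $\gamma$ is a negative power of $\rho$ and $k$ is positive, bounded and decreasing. Since $D\log\kappa=\alpha b^2\nu/r$, this proves \eqref{s3}.

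By \eqref{I1}, \eqref{s2} and \eqref{s3},
\[
\osc(r\la)\lesssim\delta+\int_0^u\gamma|D\rho|\,du'\lesssim\delta^{\frac12}.
\]
As $|Q|\lesssim\rho^{1/2}$, we obtain $|Q|\osc\la\lesssim\gamma$. Since $\kappa\mu=\kappa-\la$, equation \eqref{W2} reads
\[
D\theta=\frac\nu r\Bigl(\kappa\,(2z+rR-2\alpha VP)+(\kappa-\la)Q\Bigr).
\]
Therefore $\osc D\theta\lesssim\gamma|D\rho|/\rho$. Integration in $u$ gives the first estimate in \eqref{strip}.

Finally, $\theta=\la a+\la P$ and $\la=\kappa N\lesssim kN_1=\la(u,v_1)$ on $J$. By \eqref{s1} and \eqref{s3}, $\int_J\theta^2dv\lesssim\rho\,\la(u,v_1)$. This is the second estimate.
\end{proof}

\section{Non-concentration under bounded blue-shift}\label{S5}
In this section we assume that
\begin{equation}\label{H}
u_*(v_2)<\infty\qquad\text{and}\qquad\inf\la>0\ \text{ on }\{u<u_*(v_2),\ v\le v_2\}.
\end{equation}
Constants may depend on the solution. By \eqref{I3}, $\la\sim\kappa\sim N\sim1$, and by Lemma~\ref{L:z}, $|z|\lesssim1$.

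Let $\tau(u)$ be the value of $v$ on the axis at time $u$. It is strictly increasing, and we use it to label the cones. Put
\[
\ell=v-\tau\sim r,\qquad v_*=\lim_{u\uparrow u_*(v_2)}\tau(u)\le v_2 .
\]

Given a point $(u,v)$ off the axis, choose $v_1<v$ with $v-v_1=\eta_0\,r(u,v_1)$. Lemma~\ref{L:strip} then gives $|\theta(u,v)|\lesssim1$. With \eqref{Zest} we obtain
\begin{equation}\label{crit}
q\lesssim1,\qquad|Y|+|\pa_rp|\lesssim\frac1r .
\end{equation}
Thus $p$ stays comparable to $p(r)$ on an interval of length $\sim r|p(r)|$ to the left of $r$, so $|p|^3\lesssim\sigma^2$. By \eqref{sigmu},
\begin{equation}\label{interp}
q^3\lesssim\mu\qquad\text{for }r\le r_* .
\end{equation}

\begin{prop}\label{P:nc}
Under \eqref{H}, $\sup_{v\le v_*}q(\tau,v)\to0$ as $\tau\uparrow v_*$.
\end{prop}

\begin{proof}
Suppose not. Then, for every sufficiently small $\eps>0$, the set
\[
\mathcal C=\{(\tau,v):\ \tau<v\le v_*,\ q\ge\eps\}
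\]
contains points with $\tau$ arbitrarily close to $v_*$. We fix $\eps$ in Step 2.

\medskip
\noindent\emph{Step 1. Choice of a scale.}
On the ray $v=v_*$, \eqref{I3} and \eqref{H} give $\int b^2\,dr/r<\infty$. Hence $\int_0^rb^2=o(r)$ as $r\to0$. Along this ray $dw/dr=b+P$ and $w\to0$, so $z=o(1)$ and $V=o(1)$. By \eqref{E2}, $m=o(r)$. Since $m$ increases with $v$, we get $m=o(v_*-\tau)$ throughout $v\le v_*$. On $\mathcal C$ we have $m\gtrsim\eps^3\ell$ by \eqref{interp}. Therefore $\ell=o(v_*-\tau)$ on $\mathcal C$.

Let $\eta>0$ be small. Choose $\tau_0$ such that $\ell\le\frac\eta2(v_*-\tau)$ on $\mathcal C\cap\{\tau\ge\tau_0\}$, and put $\ell_0=\min\{1,\frac\eta2(v_*-\tau_0)\}$. Let $\tau'>\tau_0$ be a time at which $\mathcal C$ has a point. Maximize $\ell+\eta\tau$ over the compact set $\mathcal C\cap\{\tau_0\le\tau\le\tau'\}$, and let $(\tau_1,\ell_1)$ be a maximizer. Then
\[
\eta\tau'\le\ell_1+\eta\tau_1\le\eta v_*-\tfrac\eta2(v_*-\tau_1).
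\]
So $\tau_1\to v_*$ and $\ell_1\to0$ as $\tau'\to v_*$. We take $\tau'$ so close to $v_*$ that
\begin{equation}\label{choice}
v_*-\tau_1\le\tfrac12(v_*-\tau_0),\qquad\ell_1\le\eta^7\ell_0 .
\end{equation}

Define
\[
\rho(\tau)=\ell_1+\eta(\tau_1-\tau),\qquad\mathcal W=\{\tau_0\le\tau\le\tau_1,\ \rho(\tau)\le\ell\le\rho(\tau)/\eta\}.
\]
On $\mathcal W$ we have $v\le\tau_1+\ell_1/\eta<v_*$, and $q\le\eps$ by maximality. If we follow an incoming ray backwards from a point of $\mathcal W$, the ratio $\rho/\ell$ does not increase, and the ray stays in $\mathcal W$ until $\tau=\tau_0$. For $\tau\le\tau_0$ we have $\ell\ge\rho(\tau_0)\ge\ell_0$ on it.

\medskip
\noindent\emph{Step 2. Decay away from the core.}
From now on constants are independent of $\eta$. We claim that
\begin{equation}\label{boot}
q^2\le\omega:=\frac\rho\ell+\Bigl(\frac\ell{\ell_0}\Bigr)^{\frac12}\qquad\text{on }\mathcal W .
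\end{equation}
This is clear at $\tau=\tau_0$, where $\omega\ge1$. Suppose it holds up to some time, and take a point of $\mathcal W$ up to that time. At radius $s$ on the past ray of this point we have $q^2\lesssim(s/r)^{1/2}\omega$; before $\tau_0$ this follows from \eqref{crit}. Then \eqref{Zest} gives
\[
r|Y|\lesssim\omega^{\frac32}+r(1+|\log r|)\lesssim\omega^{\frac32}.
\]
Integrating $\pa_r(r^2p)=r^2Y$ from $\ell=\rho$, we get
\begin{equation}\label{pdec}
|p|\lesssim(\rho/\ell)^2+\omega^{\frac32}\lesssim\omega^{\frac32}.
\end{equation}
Since also $|p|\le\eps$, we have $p^2\lesssim\eps\min(1,\omega^{3/2})\le\eps\omega$, and
\[
\sigma^2\lesssim\eps^2\frac\rho\ell+\frac\eps\ell\int_\rho^\ell\min(1,\omega^{\frac32})\,d\ell'\lesssim\eps\omega .
\]
We fix $\eps$ so small that these bounds give $q^2\le\omega/2$. By continuity, \eqref{boot} and \eqref{pdec} hold on all of $\mathcal W$.

We now use \eqref{Zest} once more. On the past ray, $q^2|p|\lesssim(\rho/\ell)^{5/2}+(s/\ell_0)^{1/2}$, where $\rho/\ell$ is evaluated at the endpoint. Also $q^2(|P|+s)\lesssim s^{1/2}$. Hence
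\begin{equation}\label{Ydec}
r|Y|\lesssim(\rho/\ell)^{\frac52}+(\ell/\ell_0)^{\frac12}\qquad\text{on }\mathcal W .
\end{equation}

Restrict to the region $\tau_1-\ell_1/\eta\le\tau\le\tau_1$, $\ell\le\ell_1/\eta$. There $\ell_1\le\rho\le2\ell_1$, and $(\ell/\ell_0)^{1/2}\le\eta^3$ by \eqref{choice}. Rescale by dividing $r,u,v,w,m$ by $\ell_1$. The dimensionless quantities $z,p,a,b,V,\mathcal R$ are unchanged. Write $\langle r\rangle=1+r$. By \eqref{crit}, \eqref{Ydec} and Lemma~\ref{L:str},
\begin{equation}\label{resc}
\begin{gathered}
r|Y|\lesssim\langle r\rangle^{-\frac52},\qquad|p|\lesssim\langle r\rangle^{-2},\qquad|w|+m\lesssim\min(1,r),\\
|a-p|+|V-z^2|+|\mathcal R|\lesssim\eta^3 .
\end{gathered}
\end{equation}
Here the bounds on $p$, $w$ and $m$ follow from the bound on $Y$ by integration, using $\mu\lesssim\sigma^2$. At the maximizer, $r\sim1$ and $m\gtrsim\eps^3$.

\medskip
\noindent\emph{Step 3. A nonradiating limit.}
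Let $\Lambda=\eta^{-1/2}$. Replace $u$ by the retarded time $t$ with $dt=e^{\beta(u,\Lambda)}du$, and $t=0$ on the cone $\tau_1$. The equations keep their form, and now $\beta(t,\Lambda)=0$. Along $r=\Lambda$ we have $dv/dt=N/(2\la)\sim1$ and $v-\tau\sim\Lambda$. Hence \eqref{resc} holds for $-\Lambda\le t\le0$, $r\le\Lambda$, when $\eta$ is small.

By \eqref{E1} and \eqref{E2}, on $r=\Lambda$,
\[
\pa_tm=\frac\alpha4N^2(a^2-b^2),\qquad\pa_tw=\frac N2(a-b),\qquad|a|\lesssim\Lambda^{-2}.
\]
Since $m$ is bounded, $\int_{-\Lambda}^0b^2dt\lesssim1$. Also $m(t,\Lambda)\ge m(0,\Lambda)-O(\Lambda^{-3})\gtrsim\eps^3$. There is an interval $I\subset[-\Lambda,0]$ of length $\Lambda^{1/3}$ on which $\int_I(a^2+b^2)\,dt\lesssim\Lambda^{-2/3}$. On $I$ the oscillations of $m(\cdot,\Lambda)$ and $w(\cdot,\Lambda)$ are $O(\Lambda^{-1/6})$.

Translate the midpoint of $I$ to $t=0$ and let $\eta\to0$ along a sequence. By \eqref{W2} and \eqref{resc}, the functions $p$ are uniformly locally Lipschitz in $(t,r)$ for $r>0$. So a subsequence converges locally uniformly on $\mathbb R\times(0,\infty)$. We may also assume that $w(t,\Lambda)$ and $m(t,\Lambda)$ converge to constants $A$ and $M_\infty>0$. Integrating \eqref{E1} inwards from $\Lambda$ and using \eqref{resc}, we see that $w,m,\beta$ converge locally uniformly as well.

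We keep the same letters for the limits. They satisfy $N\sim1$, the first line of \eqref{resc}, and
\begin{equation}\label{lim1}
\pa_rw=p,\qquad\pa_rm=\alpha\Bigl(\frac{Np^2}2+\frac{w^2}{r^2}\Bigr),\qquad\pa_r\beta=\frac{\alpha p^2}r,
\end{equation}
with $(w,m,\beta)\to(A,M_\infty,0)$ as $r\to\infty$.

The incoming rays obey $dt/dr=-2/G$, so they have convergent subsequences. Thus every point $(t_0,r_0)$ lies on a curve $t=t(r)$, $r\ge r_0$, along which the limit of \eqref{W2} holds:
\begin{equation}\label{lim2}
\frac{dp}{dr}=H(r,w,p,m):=\frac1N\Bigl(\frac{2w}{r^2}-\Bigl(\frac{2m}r-\frac{2\alpha w^2}{r^2}\Bigr)\frac pr\Bigr).
\end{equation}
Integrating the second equation of \eqref{W2} in time before taking the limit, we also get
\begin{equation}\label{lim3}
p(t,r)-p(t',r)=-\frac1{r^2}\int_{t'}^te^\beta w\,dt''+O\bigl(|t-t'|\,r^{-3}\bigr),\qquad r\ge1 .
\end{equation}

\medskip
\noindent\emph{Step 4. Rigidity.}
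The bound on $Y$ gives $r^2p=c(t)+O(r^{-1/2})$ for a bounded function $c$, uniformly in $t$. By \eqref{lim3}, $c(t)-c(t')=-A(t-t')$. Hence $A=0$ and $c$ is constant. In particular $|w|\lesssim1/r$.

For a function $h$, write $[h](r)=\sup_{t,t'}|h(t,r)-h(t',r)|$. We have just shown that
\[
X=\sup_{r\ge r_1}r^{\frac52}[p](r)<\infty\qquad\text{for every }r_1\ge1 .
\]
Integrating \eqref{lim1} from infinity gives $[w]\le\frac23Xr^{-3/2}$ and $[m]\lesssim Xr^{-7/2}$ for $r\ge r_1$. In the range of values that occur,
\[
\pa_wH=\frac2{r^2}+O(r^{-3}),\qquad\pa_pH=O(r^{-2}),\qquad\pa_mH=O(r^{-4}).
\]
Thus $[H]\le(\frac43+C/r_1)Xr^{-7/2}$. Integrate \eqref{lim2} from infinity along two of the curves and subtract. This gives
\[
X\le\Bigl(\frac8{15}+\frac C{r_1}\Bigr)X .
\]
For large $r_1$ it follows that $X=0$, so $p,w,m$ are independent of $t$ for $r\ge r_1$.

For $0<r_0\le r\le r_1$, equations \eqref{lim1} and \eqref{lim2} similarly give
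\[
([p]+[w]+[m])(r)\le C(r_0)\int_r^{r_1}([p]+[w]+[m])\,ds .
\]
By Gronwall's inequality the limit is static for all $r>0$. Then \eqref{lim2} becomes $\pa_r(G\pa_rw)=2e^\beta w/r^2$. Multiply by $w$ and integrate. Since $G\le1$, the boundary term $Gwp$ vanishes at $0$ and at $\infty$. Hence $w=0$, and so $m\equiv M_\infty>0$. This contradicts $2m<r$ for small $r$.
\end{proof}

\section{Regularity and stability: more estimates}\label{S6}
We keep the notation $\tau$ and $\ell=v-\tau$. For $h\in L^1(0,v_2)$ define
\[
\mathcal E(\tau,v)=\int_0^v|h(y)|\min\Bigl(1,\frac\ell{v-y}\Bigr)^{\frac12}dy .
\]
This function is nondecreasing in $v$ along each cone, and $\int_\tau^v|h|\le\mathcal E\le\|h\|_{L^1}$. Along each ray, $\ell^{-1/2}\mathcal E$ is nonincreasing in $\ell$.

\begin{lem}\label{L:small}
For every $L\ge1$ there is $\eps_0>0$ with the following property. Let $u_1<u_*(v_2)$, $v_2\le L$ and $0<r_0\le1$. Assume that on $\{u\le u_1,\ v\le v_2\}$
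\[
\frac1L\le\la\le\kappa\le L,\qquad q\le L,\qquad\text{and}\quad q\le\eps_0\ \text{ wherever }r\le r_0 .
\]
If $|Y_0-h|\le L'$ on $[0,v_2]$, then $q\le C(L,L',r_0)(\ell+\mathcal E)$ on this set.
\end{lem}

\begin{proof}
Only $r\le r_0$ matters. Let $X$ be the supremum of $q/(\ell+\mathcal E)$ there. It is finite because $Y$ is continuous. We write $C_0$ for constants which depend on $L,L',r_0$; implicit constants depend only on $L$.

At radius $s\le r_0$ on the past ray of a point with $r\le r_0$,
\[
q\lesssim\min(\eps_0,Xs)+\min\bigl(\eps_0,X(s/r)^{\frac12}\mathcal E\bigr),
\]
where $\mathcal E$ is evaluated at that point. By \eqref{Zest},
\[
|Z-h|\lesssim C_0+\int_r^{r_0}\Bigl(\frac{q^3}{s^2}+\frac{q^2}s\Bigr)ds\lesssim C_0+\eps_0X\Bigl(1+\frac{\mathcal E}r\Bigr).
\]
Insert this into $p=r^{-2}\int_\tau^vr^2Z\la^{-1}\,dv'$. Since $\mathcal E$ is monotone along the cone,
\[
|p|\lesssim\mathcal E+C_0\ell+\eps_0X(\ell+\mathcal E),
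\]
and the same bound holds for $\sigma$. Thus $X\lesssim C_0+\eps_0X$, which proves the lemma for small $\eps_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:blue}]
Assume \eqref{H}. By \eqref{crit}, the first two hypotheses of Lemma~\ref{L:small} hold with some $L$, uniformly for $u_1<u_*(v_2)$. By Proposition~\ref{P:nc} and the regularity at earlier times, there is $r_0$ such that $q\le\eps_0/4$ whenever $r\le r_0$ and $v\le v_*$.

Let $v_3=\min(v_2,v_*+\eta)$, and let $X(u_1)$ be the supremum of $|Y|$ on $\{u\le u_1,\ v\le v_3\}$. Integrating $\pa_r(r^2p)=r^2Y$ from the ray $v_*$, we get $q\le\eps_0/2+C\eta X$ where $r\le r_0$ and $v\le v_3$. As long as $C\eta X\le\eps_0/2$, Lemma~\ref{L:small} with $h=0$ gives $q\lesssim r$. Then \eqref{Zest} gives $X\le C_0$, with $C_0$ independent of $\eta$ and $u_1$. For small $\eta$, a continuity argument shows that $X\le C_0$ for all $u_1<u_*(v_2)$.

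On $v\ge v_*+\eta$ we have $r\gtrsim\eta$, so $Y$ is bounded there by \eqref{crit}. This contradicts Proposition~\ref{P:loc}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:stab}]
We use the formulation $Dx=\mathcal F(x)$, $x=(r,Z)$, of Appendix~\ref{AB}. Let $h=\bar Y_0-Y_0$. On the initial cone $|\bar p-p|\le\eps$. Hence $\bar\mu\lesssim(r+\eps)^2$ there, and the linear equation \eqref{E1} for $m$ gives
\begin{equation}\label{N0}
\sup_{v\le v_2}|\bar N(0,v)-N(0,v)|\to0\qquad\text{as }\eps\to0 .
\end{equation}
So $\bar\kappa$ is uniformly bounded.

Assume that $|\bar r-r|+|\bar\la-\la|+|\bar p-p|\le\eps_1$ on a time interval $[0,u_2]$ with $u_2\le u_1$. Here $\eps_1$ is a small constant which depends on the reference solution. Then $\bar\la\sim1$ and $\bar q\lesssim\bar r+\eps_1$. For small $\eps_1$, Lemma~\ref{L:small} applies to the barred solution with $r_0=\eps_1$. It gives
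\begin{equation}\label{st1}
\bar q\lesssim\bar r+\mathcal E\le\bar r+\eps .
\end{equation}

We first control the blue-shift near the axis. Fix $y<v$. As a function of $v'\in(\tau,v)$, the kernel of $\mathcal E(\tau,v')$ at $y$ is bounded by $\min(1,\ell/(v-y))^{1/2}$ and vanishes for $v'<y$. By \eqref{st1} and Minkowski's inequality,
\[
\bar\sigma\lesssim\ell+\int_0^v|h(y)|\min\Bigl(\frac\ell{v-y},\frac{v-y}\ell\Bigr)^{\frac12}dy .
\]
The last term has norm $O(\eps)$ in $L^2(d\ell/\ell)$, and changes by a bounded factor when $\ell$ is replaced by $\bar r$. Put $s_0=\sqrt\eps$. On each incoming ray we get
\begin{equation}\label{st2}
\int_{\{0<\bar r<s_0\}}|\pa_r\bar G|\,du\lesssim\int_0^{s_0}\bar\sigma^2\,\frac{ds}s\lesssim\eps .
\end{equation}
Integrating in $v$ gives $\int|\bar G(u,s_0)-1|\,du\lesssim\eps$, where $\bar G$ is evaluated at radius $s_0$, for those $u$ at which this radius occurs. Since $\bar N=1+O(\eps)$ at that radius, $E(u)=e^{\bar\beta(u,s_0)}$ satisfies
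\begin{equation}\label{st3}
\int|E-1|\,du\lesssim\eps .
\end{equation}

Next we remove the rough part of $\bar Z$. Define
\[
\tilde Z(u,v)=Z(0,v)+\int_0^u\mathbf 1_{\{\bar r>s_0\}}D\bar Z\,du',\qquad\tilde x=(\bar r,\tilde Z).
\]
By \eqref{st1} and the proof of \eqref{Zest}, $\tilde Z$ is uniformly bounded. Moreover $\bar Z-h-\tilde Z$ vanishes for $\bar r\ge s_0$, and is $O(\eps+\eps^3/\bar r)$ for $0<\bar r<s_0$.

Mark with a tilde the quantities computed from $\tilde x$. The barred and tilded quantities share the radius function $\bar r$, which we call $s$. Then $|\bar p-\tilde p|\lesssim\eps$ and $|\bar w-\tilde w|\lesssim\eps s$. For $s\ge s_0$ we have $\bar q\lesssim s$, and \eqref{E1} gives
\[
|\bar m-\tilde m|\lesssim s_0^3+\eps s^2,\qquad|\bar\beta-\log E-\tilde\beta|\lesssim\eps .
\]
By \eqref{smooth}, for $s\ge s_0$,
\[
\pa_r\bar G=E\bigl(\pa_r\tilde G+O(\sqrt\eps)\bigr),\qquad e^{\bar\beta}\bar F=E\bigl(e^{\tilde\beta}\tilde F+O(\sqrt\eps)\bigr).
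\]
For $s<s_0$, both $\pa_r\tilde G$ and $\tilde F$ are $O(\sqrt\eps)$. Combining these facts with \eqref{st2} and \eqref{st3}, we obtain
\[
\Bigl\|\tilde x(u)-x(0)-\int_0^u\mathcal F(\tilde x)\,du'\Bigr\|_{C^1\times C^0}\lesssim\sqrt\eps .
\]
Since $\mathcal F$ is Lipschitz, Gronwall's inequality gives $\|\tilde x-x\|\lesssim\sqrt\eps$. Then $|\tilde p-p|\lesssim\sqrt\eps$ by \eqref{lip}.

For small $\eps$ this improves the assumption made above. In particular $\bar\la$ stays bounded below. By Theorem~\ref{T:blue}, the barred solution exists beyond $u_1$.
\end{proof}

\section{Proof of weak cosmic censorship}\label{S7}
We begin with two elementary bounds. Since $\Gamma<1$, \eqref{I1} gives
\begin{equation}\label{lalow}
\la(u,v)\ge\exp\Bigl(-\frac1{2r(u,v)}\int_0^ue^\beta\,du'\Bigr),
\end{equation}
the integral being taken along the ray $v$. Next, if $m\le r_1/4$ on a cone, then $N\ge\frac12$ for $r\ge r_1$, and \eqref{E1} gives
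\begin{equation}\label{betaup}
\beta(u,r)\le\beta(u,r_1)+1\qquad\text{for }r\ge r_1 .
\end{equation}
This always applies when $r_1\ge r_M:=4M+1$.

\begin{lem}\label{L:ext}
We have $u_*>0$, and $T(u)<\infty$ for $u<u_*$. If $T_*<\infty$, then $\inf\la=0$ on $\{u<u_*,\ v\le v_2\}$, where $v_2=r_M+1+T_*/2$.
\end{lem}

\begin{proof}
Suppose that $u_1<u_*(v_1)$ and $r(u_1,v_1)\ge r_M$. For $u\le u_1$ and $v\ge v_1$, as long as the solution exists, $\beta$ is uniformly bounded by \eqref{betaup} and $\la$ is uniformly bounded below by \eqref{lalow}. By Theorem~\ref{T:blue} the solution exists up to $u_1$ for all $v$, and $r(u_1,v)\to\infty$. Thus $u_1\le u_*$ and $T(u_1)<\infty$. Taking $v_1=r_M+1$ and $u_1$ small gives $u_*>0$. For $u<u_*$, taking $v_1$ large gives $T(u)<\infty$.

Let $T_*<\infty$. Then $u_*\le T_*$. Since $|\nu|\le\frac12e^{\beta(u,\infty)}$, we have $r(u,v_2)\ge r_M+1$ for $u<u_*$. If $u_*(v_2)>u_*$, the first paragraph would apply with some $u_1>u_*$, which is impossible. Hence $u_*(v_2)=u_*$, and Theorem~\ref{T:blue} applies.
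\end{proof}

An affine parameter on the ray $v$, normalized on the initial cone, is $\int\la e^\beta du$. By \eqref{lalow}, for each $u<u_*$ the lower limit as $v\to\infty$ of its value at time $u$ is at least $T(u)$. So if $T_*=\infty$, the affine lengths of the incoming rays tend to infinity. This is the definition of a complete future null infinity in \cite{C99b}.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $w_0$ be exceptional. By Lemma~\ref{L:ext} there are points $(u_j,v_j)$ with $u_j<u_*$ and $v_j\le v_2$ such that
\[
r_j=r(u_j,v_j)>0,\qquad\la_j=\la(u_j,v_j)\to0 .
\]
Necessarily $u_j\to u_*$, so the $v_j$ are bounded away from zero. By \eqref{lalow} and \eqref{I3}, $N$ is bounded below on $\{u<u_*,\ v\le v_2,\ r\ge r_*\}$. By Lemma~\ref{L:z}, $z$ is bounded on $\{u<u_*,\ v\le v_2\}$.

Fix a nonzero $\chi\in C_c^\infty((0,1))$ and put
\[
\delta_j=r_j\la_j^{\frac12},\qquad J_j=[v_j,v_j+\delta_j],\qquad\chi_j(r)=\la_j^{\frac15}\,\delta_j\,\chi\Bigl(\frac{r-v_j}{\delta_j}\Bigr).
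\]
Then $d(w_0+\chi_j,w_0)\lesssim\la_j^{1/5}\to0$. The $\chi_j$ tend to zero in $C^1$ and are supported in a fixed compact subset of $(0,\infty)$. So the initial mass functions converge uniformly, and $w_0+\chi_j\in\mathcal D$ for large $j$.

Fix a large $j$. Let $\bar w_0\in\mathcal D$ be any datum sufficiently close to $w_0+\chi_j$; the required closeness depends on $j$. We show that $\bar w_0$ forms a black hole.

Since $\chi_j=0$ on $[0,v_j]$, Proposition~\ref{P:stab} gives $\bar u_*(v_j)>u_j$ and
\[
\tfrac12r_j\le\bar r(u_j,v_j)\le2r_j,\qquad\bar\la(u_j,v_j)\le2\la_j .
\]
It also gives $|\bar z|\le L$ on the ray $v_j$ up to time $u_j$, with $L$ independent of $j$. By \eqref{N0}, after increasing $L$, the hypotheses of Lemma~\ref{L:strip} on the initial cone hold as well.

Suppose that $\bar u_*(v_j+\delta_j)>u_j$. Then Lemma~\ref{L:strip} applies on $J_j$ with $\eta\sim\la_j^{1/2}$, and the two estimates \eqref{strip} give
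\[
\inf_{c\in\mathbb R}\frac1{\delta_j}\int_{J_j}(\bar p_0-c)^2\,dv\lesssim\eta+\frac{\la_j}\eta\lesssim\la_j^{\frac12}.
\]
On the other hand, $p_0$ oscillates by $O(\delta_j)$ on $J_j$, the function $\chi'$ has mean zero, and $|\bar p_0-p_0-\chi_j'|\le d(\bar w_0,w_0+\chi_j)$. So the left side is $\gtrsim\la_j^{2/5}$. For large $j$ this is a contradiction. Therefore
\[
\bar u_*\le\bar u_*(v_j+\delta_j)\le u_j<\bar u_*(v_j).
\]
In particular $\bar u_*$ is finite and the axis is regular beyond it.

Suppose that $\bar T_*<\infty$. On $\{u<\bar u_*,\ v\ge v_j\}$ we have $\bar r\ge r_j/2$, so $\bar\la$ is bounded below by \eqref{lalow}. On $\{u\le u_j,\ v\le v_j\}$ it is bounded below by compactness. This contradicts Lemma~\ref{L:ext}. Hence $\bar T_*=\infty$.

Finally, suppose that the Bondi mass were at most $r_j/8$ at some time before $\bar u_*$. It would remain so at later times. Then \eqref{betaup}, applied from the ray $v_j$, would bound $\bar\beta(u,\infty)$ up to $\bar u_*$, and $\bar T_*$ would be finite. So the Bondi mass stays above $r_j/8$, and $\bar w_0$ forms a black hole.

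We have shown that $w_0+\chi_j\in\mathcal O$ for large $j$. Since $w_0\notin\mathcal O$, it follows that $w_0\in\pa\mathcal O$. The boundary of an open set is closed and has empty interior, and the theorem follows.
\end{proof}

\appendix

\section{Some technical estimates}\label{AA}
\begin{proof}[Proof of Lemma~\ref{L:str}]
For \eqref{YM} everything follows from $P=Q=0$, $V=z^2(1-rz/2)^2$, $R=rz^3-3z^2$ and $r\pa_rz=a-z$.

Consider \eqref{SK}. Here $K_r/(2K)=r/K\le1/r$. From $\sqrt{K(r,y)}\ge\max(r,\sqrt2|\sin y|)$ we get
\[
r|f|\le|w|,\qquad\min(f^2,|f|)\lesssim|w|,\qquad\sin^2y\le\sqrt2|w|
\]
for $y$ between $0$ and $f$. Hence $|Q|\le|P|\le|f|\le|z|$, $V\le2z^2$ and $B-1\lesssim|z|/r$. For bounded $r$ and $z$ we also get $|f|\lesssim r^{1/2}$. Moreover
\[
|\Sigma|\le r^{-2}|\sin2f|\sqrt K\lesssim\frac{|z|}r .
\]
The bound on $V-z^2$ needs proof only for small $r$. It then follows from $0\le|w|-\sqrt2(1-\cos f)\le r|f|$ and $2(1-\cos f)^2=\frac12\sin^4f+O(f^6)$.

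Let $H_0(B)$ be the integrand of $R$ in \eqref{PQR}. Then
\[
|H_0(B)|+(B-1)|H_0'(B)|\lesssim B^{\frac12}(B-1),\qquad r\int_0^fB^{\frac12}dy=w,
\]
so $|R|\lesssim z^2$. The derivative bounds follow by differentiating \eqref{PQR} and $V$. One uses $r\pa_rB=-2(B-1)$ at fixed $y$, the bound $|rV_r|\le2z^2$, and $r\pa_rf=aB^{-1/2}|_{y=f}$.

For smoothness, write $f=r\phi$ as in \cite{Li}. Then
\[
\frac w{r^2}=\int_0^\phi\Bigl(1+\frac{2\sin^2(ry)}{r^2}\Bigr)^{\frac12}dy
\]
is smooth in $(r,\phi)$, with $\phi$-derivative at least $1$. So $\phi$ is a smooth function of $(r,w/r^2)$. The same substitution shows that $P/r$, $Q/r$, $V/r^2$, $R/r^2$ are smooth in $(r,\phi)$.
\end{proof}

\section{The local theory}\label{AB}
We prove Proposition~\ref{P:loc} by solving an ordinary differential equation in $C^1([-1,v_2])\times C^0([-1,v_2])$. The solutions considered in this paper are its $C^1$ solutions.

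\medskip
\noindent\emph{The equation.}
Let $x=(r,Z)$ with $\la=\pa_vr>0$ and $r(-1)<0$. Where $r>0$, regard $Y=Z/\la^2$ as a function of $r$ and define
\[
p=\frac1{r^2}\int_0^rs^2Y\,ds,\qquad w=\int_0^rp\,ds .
\]
Then define $\beta,m$ by \eqref{E1} and $F$ by \eqref{F}. Where $r\le0$, put $G=1$ and $p=F=0$. The equation is
\[
Dx=\mathcal F(x):=\bigl(-\tfrac12G,\ \tfrac12\la^2e^\beta F\bigr),\qquad x(0)=\bigl(v,\ Y_0(\max(v,0))\bigr).
\]
The value of $\mathcal F(x)$ at $v$ depends only on $x|_{[-1,v]}$.

Let $y=(p/r,\,w/r^2,\,m/r^3,\,\beta)$. By Lemma~\ref{L:str} and \eqref{E1}, the operator $r\pa_r$ maps smooth functions of $(r,w/r^2,m/r^3)$ to smooth functions of $(r,y)$. Inspecting \eqref{F}, we find smooth $\mathbb G,\mathbb F$ with
\begin{equation}\label{smooth}
\pa_rG=r\,\mathbb G(r,y),\qquad e^\beta F=r\,\mathbb F(r,y).
\end{equation}

\medskip
\noindent\emph{The Lipschitz bound.}
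Let $x,\tilde x$ lie in a bounded set on which $\la$ is bounded below, and let $\Delta=\|x-\tilde x\|$. We claim that $y,\tilde y$ are bounded and that
\begin{equation}\label{lip}
\min(r,\tilde r)\,|y-\tilde y|\lesssim\Delta\qquad\text{at equal }v,\text{ where }r,\tilde r>0 .
\end{equation}
Call a bounded quantity \emph{good} if it satisfies \eqref{lip}. Clearly $r$ and $Y$ are good, and smooth functions of good quantities are good. For $k\ge1$, if $h$ is good then so is
\[
A_kh=r^{-k-1}\int_{-1}^vr_+^k\,h\,\la\,dv' .
\]
Indeed, there is nothing to prove if $\min(r,\tilde r)(v)\le\Delta$. Otherwise $r(v)\sim\tilde r(v)$, and the two integrands differ by $O(\Delta\,r(v)^{k-1})$ on an interval of length $O(r(v))$.

The claim now follows from
\begin{gather*}
\frac pr=A_2Y,\qquad\frac w{r^2}=A_1\Bigl(\frac pr\Bigr),\qquad\beta=\alpha r^2A_1\Bigl(\frac{a^2}{r^2}\Bigr),\\
\frac m{r^3}=\alpha e^{-\beta}A_2\Bigl(e^\beta\,\frac{a^2/2+V}{r^2}\Bigr).
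\end{gather*}
By \eqref{smooth} and \eqref{lip}, $\mathcal F$ is bounded and Lipschitz on such sets. The Picard theorem gives a unique maximal solution. It can be continued as long as $\la$, $1/\la$ and $Z$ stay bounded.

\medskip
\noindent\emph{Recovery of the field equations.}
Differentiating $r^2p=\int r_+^2Z\la^{-1}dv'$ shows that $p$ is $C^1$ for $r>0$, with derivatives bounded near the axis. Hence $w,m,\beta$ are $C^1$ there too.

Equation \eqref{Z} says that $\pa_r+2/r$ annihilates $2\pa_up-\pa_r(Gp)+e^\beta S$ in the sense of distributions. This function is bounded near the axis, so it vanishes. That gives \eqref{W}, and hence \eqref{E3} and \eqref{I4}. The identities \eqref{I1} use only \eqref{E1}.

It remains to check \eqref{E2}. We work on a time interval on which $N>0$. Let
\[
\Xi=Dm-\alpha\nu\Bigl(\frac{Nb^2}2+V\Bigr)=Dm+\alpha\bigl(e^{-\beta}(\nu b)^2-\nu V\bigr).
\]
Then $D\log\kappa=\alpha\nu b^2/r+2\Xi/(rN)$, and
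\[
\pa_v\Xi=\alpha D\Bigl(\frac{(\la a)^2}{2\kappa}+\la V\Bigr)+\alpha\,\pa_v\bigl(e^{-\beta}(\nu b)^2-\nu V\bigr).
\]
By \eqref{I1} and \eqref{I4}, all terms cancel except those in which the derivative falls on $\kappa$ or $\beta$. These add up to $-\Xi\,\pa_v\beta$. Thus $e^\beta\Xi$ is constant on each cone, and it vanishes on the axis. This proves \eqref{E2}, and with it \eqref{I3}.

Now $N=\la/\kappa\ge\la\,N(0,v)$, so $N$ remains positive as long as the solution exists. Moreover $\la$ is bounded above. The continuation criterion in Proposition~\ref{P:loc} follows. \qed

\end{document}
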